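\documentclass[a4paper]{amsproc}
\usepackage{amssymb}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\fa}{\mathfrak{a}}
\newcommand*{\W}{\mathcal{W}}
\newcommand*{\Cone}{\mathcal{C}}
\newcommand*{\Hil}{\mathcal{H}}
\newcommand*{\Dist}{\mathcal{D}'}
\newcommand*{\MR}{\mathcal{R}}
\newcommand*{\MT}{\mathcal{T}}
\newcommand*{\MK}{\mathcal{K}}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\jap}[1]{\langle#1\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

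\begin{document}

\title[Resonances and periodic tori]{On the resonances of an Anosov action and the distribution of its periodic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(\R^\kappa\) act on a closed manifold by a smooth Anosov action. We prove that there are infinitely many Ruelle--Taylor resonances. More precisely, for each \(\delta>0\), some tube around the imaginary subspace contains at least \(r^{\kappa-\delta}\) distinct resonances up to height \(r\), for all large \(r\). The exponent \(\kappa\) is optimal. We also prove a trace formula that expresses the periodic tori through the resonances, and we deduce asymptotic formulas for the periodic tori.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let \(M\) be a closed smooth manifold of dimension \(n\) and let \(\varphi\) be a smooth, locally free action of \(\fa=\R^\kappa\) on \(M\), with \(1\le\kappa<n\). Let \(E_0\) be the tangent bundle of the orbits. The action is \emph{Anosov} if there are a continuous invariant splitting \(TM=E_0\oplus E_s\oplus E_u\) and an element \(a\in\fa\) such that
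\[
\norm{d\varphi_{ta}|_{E_s}}+\norm{d\varphi_{-ta}|_{E_u}}\to0\qquad(t\to+\infty).
\]
These elements \(a\) form an open convex cone \(\W\), the \emph{Weyl chamber}. For \(\kappa=1\) we get the Anosov flows. Examples of higher rank are Weyl chamber flows, suspensions of groups of toral automorphisms and products of Anosov flows (see~\cite{KS}).

Two discrete objects are attached to such an action. The first is spectral. Let \(U_au=u\circ\varphi_{-a}\) and let \(E_u^*\subseteq T^*M\) be the annihilator of \(E_0\oplus E_u\). A complex linear form \(\lambda\) on \(\fa\) is a \emph{resonance} if there is a distribution \(u\neq0\) with
\[
\WF(u)\subseteq E_u^*,\qquad U_au=e^{\lambda(a)}u\quad\text{for all }a\in\fa .
\]
Its \emph{multiplicity} \(m(\lambda)\) is the dimension of the corresponding generalized eigenspace. These are the Ruelle--Taylor resonances of Guedes Bonthonneau, Guillarmou, Hilgert and Weich~\cite{GGHW}, who proved that they form a discrete set. For flows they are the Pollicott--Ruelle resonances.

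The second object is geometric. A compact orbit \(\tau\) is a torus \(\fa/L(\tau)\), and we write \(\vol(\tau)\) for the covolume of its period lattice \(L(\tau)\). For \(a\in L(\tau)\), let \(P_{\tau,a}\) be the map induced by \(d\varphi_{-a}\) on \(T_xM/E_0\) at some \(x\in\tau\). We obtain a positive measure on \(\W\),
\[
\nu=\sum_\tau\ \sum_{a\in L(\tau)\cap\W}\frac{\vol(\tau)}{\abs{\det(1-P_{\tau,a})}}\,\delta_a .
\]

The constant function shows that \(0\) is a resonance, but the construction in~\cite{GGHW} does not show that there are any others. For flows, Jin and Zworski~\cite{JZ} proved that some strip contains infinitely many, and Jin and Tao~\cite{JT} obtained at least \(r^{1-\delta}\) up to height \(r\), counted with multiplicity, in a strip that depends on \(\delta\). For Weyl chamber flows, Hilgert, Weich and Wolf~\cite{HWW} obtained a lower bound of Weyl type by representation theory. As far as we know, it has been open whether a general Anosov action with \(\kappa\ge2\) has even one non-zero resonance.

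We settle this existence problem for all smooth Anosov actions, with no assumption of transitivity or of an invariant volume. For every \(\delta>0\) there is \(A\) such that
\begin{equation}\label{eq:intro_lower}
\#\{\text{distinct resonances }\lambda: \abs{\RE\lambda}\le A,\ \abs{\IM\lambda}\le r\}\ge r^{\kappa-\delta}
\end{equation}
for all large \(r\) (Theorem~\ref{the:lower}). The imaginary parts can even be chosen at mutual distance at least \(1\). We also show that a single tube attains the exponent \(\kappa\) along a sequence of heights, if multiplicities are counted. Both refinements appear to be new for flows as well. Suspensions of toral automorphisms have only \(O(r^\kappa)\) resonances in each tube, so the exponent cannot be improved. We do not know whether \(r^{\kappa-\delta}\) can be replaced by \(cr^\kappa\).

The link between the two objects is a trace formula. Put \(\hat f(\lambda)=\int f(a)e^{\lambda(a)}\,da\). Given \(B>0\), we show for large \(A\) that
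\begin{equation}\label{eq:intro_trace}
\int f\,d\nu=\sum_{\abs{\RE\lambda}\le A}m(\lambda)\hat f(\lambda)+O\bigl(e^{-B\abs a}\norm f_{C^{n+\kappa+1}}\bigr)
\end{equation}
if \(f\) is supported in the unit ball around \(a\) and \(a\) tends to infinity in a closed cone inside \(\W\cup\{0\}\) (Theorem~\ref{the:trace}). The number of derivatives in the error does not depend on \(B\). For \(\kappa=1\), this is a form of the local trace formula of~\cite{JZ}.

The proofs for flows use the meromorphic continuation of a zeta function whose divisor consists of the resonances (\cite{GLP,DZ}). For \(\kappa\ge2\), the resonances are isolated points of \(\C^\kappa\) and so are not the divisor of any function. We use instead the operators
\[
R_\xi=\int\psi(a)e^{-i\xi(a)}U_a\,da,\qquad\xi\in\fa^*,
\]
for a fixed \(\psi\in C_c^\infty(\W)\). Such operators are central to~\cite{GGHW}, and Guedes Bonthonneau, Guillarmou and Weich~\cite{GGW} computed their flat traces and continued the associated determinants. What we need in addition is uniformity in \(\xi\). We prove in Section~\ref{sec:det} that the flat determinant of \(1-zR_\xi\) is at most \(\exp(C(1+\abs\xi)^n)\) on any fixed disk, with an exponent \(n\) that is independent of the disk. The method is the triangular decomposition of Baladi and Tsujii~\cite{BT}, with all frequencies up to a multiple of \(\abs\xi\) placed in the trace class part. Sections~\ref{sec:trace} and~\ref{sec:lower} derive \eqref{eq:intro_trace} and \eqref{eq:intro_lower} from this estimate.

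In Section~\ref{sec:tori} we count periodic tori. Their exponential growth rate is a piecewise linear function on \(\W\), and the leading constant on each linear piece is a positive integer. If the action preserves a smooth volume and is weakly mixing, then the translates of \(\nu\) converge to Lebesgue measure. Averaged equidistribution theorems for periodic tori of transitive or minimal actions are proved in~\cite{GGW,Humbert}. Precise asymptotics for Weyl chamber flows are due to Deitmar~\cite{Deitmar} and to Dang and Li~\cite{DL}.

\section{Averaged transfer operators and their flat traces}

This section fixes the notation and recalls the geometric side of the trace formula. We allow coefficients in a vector bundle, because this lets us remove the weights from \(\nu\) in Section~\ref{sec:tori}. We use the calculus of wave front sets as in~\cite[Section~8.2]{Hormander} and the semiclassical calculus as in~\cite{Zworski}.

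\subsection{Conventions}

We equip \(\fa\) and \(\fa^*\) with the Euclidean norm and Lebesgue measure, put \(\jap\xi=1+\abs\xi\), and fix a smooth Riemannian metric on \(M\). A \emph{proper cone} is a closed convex cone contained in \(\W\cup\{0\}\). By compactness and submultiplicativity, \(\norm{d\varphi_a|_{E_s}}\) and \(\norm{d\varphi_{-a}|_{E_u}}\) decay exponentially in \(\abs a\) on each proper cone.

Let \(\Phi_a=(d\varphi_a)^{-T}\) be the induced action on \(T^*M\). The annihilator \(E_0^\perp\) of \(E_0\) is a smooth invariant subbundle. It splits as \(E_s^*\oplus E_u^*\), where \(E_s^*\) annihilates \(E_0\oplus E_s\), and we write \(\eta=\eta_s+\eta_u\) accordingly. As \(a\to\infty\) in a proper cone, \(\Phi_a\) contracts \(E_s^*\) and expands \(E_u^*\) exponentially. Every covector \(\eta\) restricts to a linear form \(\eta|_\fa\) on \(E_0\cong\fa\).

Let \(E\) be a smooth Hermitian vector bundle with a smooth lift \(\varphi^E\) of the action by linear maps, which need not be isometric. On sections we put \(U_au=\varphi_a^E\circ u\circ\varphi_{-a}\), and we define first order operators \(X_b\) by \(\partial_bU_a=-U_aX_b\). There is \(\gamma\ge0\) with
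\begin{equation}\label{eq:gamma}
\norm{U_au}_\infty\le Ce^{\gamma\abs a}\norm u_\infty .
\end{equation}
In the \emph{scalar case}, where \(E\) is the trivial line bundle with the trivial lift, we take \(\gamma=0\).

Let \(\Dist_u\) be the space of distributional sections with wave front set in \(E_u^*\). It is invariant under all \(U_a\). Let \(\Res_E(\lambda)\) consist of those \(u\in\Dist_u\) that are annihilated by all sufficiently long products of operators \(X_b+\lambda(b)\). We put \(m_E(\lambda)=\dim\Res_E(\lambda)\) and call \(\lambda\) a resonance if \(m_E(\lambda)\ne0\). Finally, let
\[
\nu_E=\sum_\tau\ \sum_{a\in L(\tau)\cap\W}\frac{\vol(\tau)\,\tr(\varphi_a^E|_{E_x})}{\abs{\det(1-P_{\tau,a})}}\,\delta_a,\qquad x\in\tau .
\]
In the scalar case, \(m_E=m\) and \(\nu_E=\nu\).

\subsection{The flat trace}

For \(f\in C_c^\infty(\W)\) let \(U(f)=\int f(a)U_a\,da\). The Schwartz kernel of \(a\mapsto U_a\) is conormal to \(\{x=\varphi_ay\}\subseteq\fa\times M\times M\). Integration in \(a\) retains only the covectors that annihilate \(E_0\). Thus the wave front relation of \(U(f)\) is contained in
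\begin{equation}\label{eq:WF}
\{(\Phi_a\eta,\eta): a\in\supp f,\ \eta\in E_0^\perp\setminus0\}.
\end{equation}
The next lemma is Guillemin's formula~\cite{Guillemin}, which was extended to Anosov actions in~\cite{GGW}.

\begin{lemma}\label{lem:flat}
The sum defining \(\nu_E\) is locally finite on \(\W\). Let \(\Pi_l\) be smoothing operators that are bounded in \(\Psi^0\) and converge to the identity in \(\Psi^1\). Then
\[
\lim_{l\to\infty}\tr\bigl(U(f)\Pi_l\bigr)=\int f\,d\nu_E\qquad\text{for all }f\in C_c^\infty(\W).
\]
\end{lemma}

\begin{proof}
The map \((a,x)\mapsto(x,\varphi_{-a}x)\) from \(\W\times M\) to \(M\times M\) is transverse to the diagonal. Indeed, if \(\varphi_ax=x\), then the derivatives in \(a\) span \(E_0\), and \(1-d\varphi_{-a}\) is invertible on \(E_s\oplus E_u\). So \(\{(a,x):\varphi_ax=x\}\) is a closed submanifold of dimension \(\kappa\). It is a disjoint union of sets \(\{a\}\times\tau\) with orbits \(\tau\). Each of these is open in it and hence also closed. Therefore these orbits are compact and the sum is locally finite.

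The relation \eqref{eq:WF} contains no pair \((\eta,\eta)\). Hence the kernel of \(U(f)\) can be restricted to the diagonal. The kernels of \(U(f)\Pi_l\) converge to it in the space of distributions with that wave front set, and restriction is sequentially continuous there \cite[Theorem~8.2.4]{Hormander}. So the traces converge to the integral of the restricted kernel.

To compute it near \(\{a_0\}\times\tau\), use coordinates \((b,y)\in\fa\times\R^{n-\kappa}\) in which the action translates \(b\) and \(\tau=\{y=0\}\). Then
\[
\varphi_{-a}(b,y)=(b-a+a_0+c(y),F(y)),\qquad c(0)=0,\quad dF(0)=P_{\tau,a_0}.
\]
The restricted kernel is the integral in \(a\) of \(f(a)\,\delta(a-a_0-c(y))\,\delta(y-F(y))\) times the fiber trace. Integration in \(y\) and \(b\) gives the asserted term.
\end{proof}

We shall twice need the following elementary bound.

\begin{lemma}\label{lem:conv}
Let \(\psi\in C_c(\fa)\) be non-negative, and positive on a compact set \(Y\). There is \(C\) such that \(\psi^{*k}(ky)\ge e^{-Ck}\) for all \(y\in Y\) and \(k\ge1\).
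\end{lemma}

\begin{proof}
We have \(\psi\ge c>0\) on the \(2\rho\)-neighborhood of \(Y\) for some \(\rho>0\). Write \(\psi^{*k}(ky)\) as the integral of \(\prod_{j=1}^k\psi(x_j-x_{j-1})\) with \(x_0=0\) and \(x_k=ky\), and restrict to \(\abs{x_j-jy}\le\rho\).
\end{proof}

\section{A determinant estimate that is uniform in the frequency}\label{sec:det}

We write \(R_\xi\) as an infinite matrix by cutting phase space into dyadic pieces of a stable and an unstable cone. Hyperbolicity makes this matrix strictly triangular up to a trace class error. Suitable weights make the triangular part as small as we like, while the trace norm of the error remains \(O(\jap\xi^n)\).

\subsection{A decomposition of phase space}

Choose a classical pseudodifferential operator \(Q_-\) of order \(0\) on \(E\) that is microlocally zero near \(\{\eta\in E_0^\perp:\abs{\eta_u}\ge2\abs{\eta_s}\}\) and microlocally the identity near \(\{\eta\in E_0^\perp:\abs{\eta_s}\ge2\abs{\eta_u}\}\). Let \(Q_+=1-Q_-\) and \(\Gamma_\pm=\WF(Q_\pm)\cap E_0^\perp\). Thus
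\[
\Gamma_+\subseteq\{\abs{\eta_s}\le2\abs{\eta_u}\},\qquad\Gamma_-\subseteq\{\abs{\eta_u}\le2\abs{\eta_s}\}.
\]
The operators \(Q'_\pm=Q_\pm(3-2Q_\pm)\) satisfy \(\WF(Q'_\pm)\subseteq\WF(Q_\pm)\) and the exact identity \(Q'_+Q_++Q'_-Q_-=1\).

Call \(a\in\W\) \emph{long} if
\begin{equation}\label{eq:long}
\begin{aligned}
&\abs{\Phi_a\eta}>4\abs\eta\ \text{ and }\ \Phi_a\eta\notin\Gamma_-&&\text{for all }\eta\in\Gamma_+,\\
&\abs{\Phi_{-a}\eta}>4\abs\eta&&\text{for all }\eta\in\Gamma_- .
\end{aligned}
\end{equation}
This is an open condition, and all sufficiently large elements of a proper cone are long. For the rest of this section, \(\psi\in C_c^\infty(\W)\) is supported in the set of long elements. Constants may depend on \(\psi\), but never on \(\xi\). Put
\[
R_\xi=U(\psi e^{-i\xi}),\qquad t_k(\xi)=\int\psi^{*k}(a)e^{-i\xi(a)}\,d\nu_E(a).
\]
Since \(R_\xi^k=U(\psi^{*k}e^{-i\xi})\), the number \(t_k(\xi)\) is the flat trace of \(R_\xi^k\).

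Take smooth functions \(\chi_0,\chi\colon[0,\infty)\to[0,1]\) such that \(\chi_0=1\) on \([0,1]\), \(\chi_0=0\) on \([2,\infty)\) and \(\chi(t)^2=\chi_0(t)^2-\chi_0(2t)^2\). Let \(\Delta\ge0\) be a connection Laplacian on \(E\). Let \(\omega=C_*\jap\xi\), where \(C_*\ge1\) is fixed in the next lemma, and put
\[
\Theta_0=\chi_0(\sqrt\Delta/\omega),\qquad\Theta_l=\chi(\sqrt\Delta/2^l\omega)\quad(l\ge1).
\]
Then \(\sum\Theta_l^2=1\), and \(\Theta_l\) has rank \(O((2^l\omega)^n)\) by Weyl's law. For an index \(\alpha=(\sigma,l)\) with \(\sigma\in\{+,-\}\) and \(l\ge0\), define
\[
J_\alpha=\Theta_lQ_\sigma,\qquad J'_\alpha=Q'_\sigma\Theta_l,\qquad j(\alpha)=\sigma l\in\Z .
\]
We have \(\sum_\alpha J'_\alpha J_\alpha=1\) on distributions. Let \(\MR_{\alpha\beta}=J_\alpha R_\xi J'_\beta\). These operators are bounded on \(L^2\) by a constant \(C_0\) independent of \(\alpha\), \(\beta\) and \(\xi\).

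\begin{lemma}\label{lem:forbidden}
If \(C_*\) is large enough, the following holds. Let \(\alpha=(\sigma,l)\) and \(\beta=(\sigma',l')\) satisfy \(j(\alpha)\le j(\beta)\) and \(l^*:=\max(l,l')\ge1\). Then
\[
\norm{\MR_{\alpha\beta}}_{L^2\to L^2}\le C_p(2^{l^*}\omega)^{-p}\qquad\text{for every }p .
\]
\end{lemma}

\begin{proof}
We use the semiclassical parameter \(h=(2^{l^*}\omega)^{-1}\). Then \(\Theta_{l^*}=\chi(h\sqrt\Delta)\) is microsupported in \(1/2\le\abs\eta\le2\). Away from the zero section, \(Q_\pm\) and \(Q'_\pm\) act as semiclassical pseudodifferential operators. Fix an integer \(q\) with \(2^{-q}\abs\eta\le\abs{\Phi_a\eta}\le2^q\abs\eta\) for all \(a\in\supp\psi\).

Suppose first that \(\abs{l-l'}>q+3\). The cutoff with the smaller index does not change when we multiply it by \(\chi_0(2^{q+3}h\sqrt\Delta)\). This operator is microsupported in \(\abs\eta\le2^{-q-2}\), which \(\Phi_{\pm a}\) maps into \(\abs\eta\le1/4\). By Egorov's theorem, \(J_\alpha U_aJ'_\beta=O(h^\infty)\) uniformly for \(a\in\supp\psi\).

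Now let \(\abs{l-l'}\le q+3\). As functions of \(h\sqrt\Delta\), the cutoffs \(\Theta_l\) and \(\Theta_{l'}\) come from a finite list. Let \(Z\) be the set of covectors \(\eta\) in the microsupport of \(J'_\beta\) such that \(\Phi_a\eta\) lies in the microsupport of \(J_\alpha\) for some \(a\in\supp\psi\). It is a compact subset of \(T^*M\setminus0\), and only finitely many such sets occur.

We claim that \(Z\cap E_0^\perp=\emptyset\). Otherwise there are \(\eta\in\Gamma_{\sigma'}\) and a long \(a\) with \(\Phi_a\eta\in\Gamma_\sigma\), lying in the dyadic shells of index \(l'\) and \(l\), respectively. There are three cases.
\begin{itemize}
\item If \(\sigma'=+\), then \eqref{eq:long} gives \(\sigma=+\) and \(\abs{\Phi_a\eta}>4\abs\eta\). For \(l'\ge1\) this yields \(2^{l+1}>4\cdot2^{l'-1}\), so \(l>l'\). For \(l'=0\) we have \(l=l^*>l'\).
\item If \(\sigma'=\sigma=-\), the same argument with the second line of \eqref{eq:long} gives \(l'>l\).
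\item If \(\sigma'=-\) and \(\sigma=+\), then \(j(\alpha)-j(\beta)=l+l'>0\).
\end{itemize}
Each case contradicts \(j(\alpha)\le j(\beta)\), which proves the claim.

Hence \(\abs{\eta|_\fa}\ge2c\) on all these sets \(Z\), for some \(c>0\) independent of \(C_*\). Let \(G\) be a semiclassical pseudodifferential operator that is microlocally the identity near \(Z\) and has compact microsupport in \(\{\abs{\eta|_\fa}>c\}\). By Egorov's theorem, \(J_\alpha U_a(1-G)J'_\beta=O(h^\infty)\) uniformly for \(a\in\supp\psi\).

It remains to estimate \(R_\xi G\). Let \(e_1,\dots,e_\kappa\) be the standard basis of \(\fa\) and let \(D=-h^2\sum_j(X_{e_j}+i\xi_j)^2\). Its principal symbol is \(\abs{\eta|_\fa+h\xi}^2\). If \(C_*\ge2/c\), then \(h\abs\xi\le c/2\), and \(D\) is elliptic on the microsupport of \(G\), uniformly in \(\xi\). Thus \(G=D^pG_p+O(h^\infty)\) with \(G_p\) uniformly bounded on \(L^2\). Integration by parts in \(a\) gives
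\[
R_\xi D^p=(-h^2)^p\,U\bigl(e^{-i\xi}(\partial_1^2+\dots+\partial_\kappa^2)^p\psi\bigr).
\]
Therefore \(R_\xi G=O(h^{2p})\) for every \(p\).
\end{proof}

\subsection{The flat determinant}

For integers \(N'\ge N\ge1\), let \(w(j)=Nj\) for \(j\ge0\) and \(w(j)=N'j\) for \(j\le0\). Let \(\Hil_{N,N'}\) be the Hilbert space of families \(v=(v_\alpha)\) of \(L^2\)-sections with
\[
\norm v^2=\sum_\alpha4^{-w(j(\alpha))}\norm{v_\alpha}_{L^2}^2<\infty .
\]
Split the matrix \(\MR=(\MR_{\alpha\beta})\) as \(\MT+\MK\), where \(\MT\) consists of the entries with \(j(\alpha)>j(\beta)\). On \(\Hil_{N,N'}\) we have
\begin{equation}\label{eq:TK}
\norm\MT\le4C_02^{-N},\qquad\norm\MK_{\mathrm{trace}}\le C_{N'}\jap\xi^n .
\end{equation}
The first bound follows from Schur's test: an entry of \(\MT\) has weighted norm at most \(C_02^{-N(j(\alpha)-j(\beta))}\), and \(j\) takes each value at most twice. For the second, the four entries with \(l=l'=0\) have rank \(O(\omega^n)\) and norm at most \(C_0\). By Lemma~\ref{lem:forbidden}, every other entry of \(\MK\) has weighted trace norm \(O(4^{N'l^*}(2^{l^*}\omega)^{n-p})\). This is summable for large \(p\).

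Define \(\iota u=(J_\alpha u)_\alpha\) for distributions \(u\), and \(\pi v=\sum J'_\alpha v_\alpha\). For \(v\in\Hil_{N,N'}\), this series converges in the Sobolev space \(H^{-N-1}\). We have \(\pi\iota=1\) and hence
\begin{equation}\label{eq:intertwine}
\MR^k=\iota R_\xi^k\pi\qquad(k\ge1).
\end{equation}

We use the perturbation determinant \cite[Chapter~IV, \S3]{GK}. If \(\MT\) is bounded and \(\MK\) is of trace class, then \(\det(1-z\MK(1-z\MT)^{-1})\) is holomorphic for \(\abs z\norm\MT<1\). Its order of vanishing at \(z\neq0\) is the algebraic multiplicity of \(1/z\) as an eigenvalue of \(\MR=\MT+\MK\). Near \(0\) it equals \(\exp(-\sum_{k\ge1}z^k\tr(\MR^k-\MT^k)/k)\).

\begin{proposition}\label{pro:det}
The power series
\[
d_\xi(z)=\exp\Bigl(-\sum_{k\ge1}\frac{t_k(\xi)}kz^k\Bigr)
\]
defines an entire function. For every \(\rho>0\) there is \(C_\rho\) such that
\[
\log\abs{d_\xi(z)}\le C_\rho\jap\xi^n\qquad\text{for all }\abs z\le\rho,\ \xi\in\fa^*.
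\]
\end{proposition}

\begin{proof}
The diagonal entries of \(\MT^k\) vanish, and those of \(\MR^k\) are \(J_\alpha R_\xi^kJ'_\alpha\) by \eqref{eq:intertwine}. Summing the traces of the diagonal entries of the trace class operator \(\MR^k-\MT^k\), we get
\[
\tr(\MR^k-\MT^k)=\lim_{l\to\infty}\tr(R_\xi^k\Pi_l),\qquad
\Pi_l=\sum_{\sigma=\pm}Q'_\sigma\,\chi_0(\sqrt\Delta/2^l\omega)^2\,Q_\sigma .
\]
By Lemma~\ref{lem:flat}, the limit is \(t_k(\xi)\). So for every choice of \(N\) and \(N'\), the perturbation determinant continues \(d_\xi\) to the disk \(\abs z\norm\MT<1\). Given \(\rho\), take \(N'=N\) with \(4C_02^{-N}\rho\le1/2\). Then \(\log\abs{d_\xi(z)}\le2\rho\norm\MK_{\mathrm{trace}}\) for \(\abs z\le\rho\), and \eqref{eq:TK} finishes the proof.
\end{proof}

\subsection{The zeros of the determinant}

\begin{proposition}\label{pro:zeros}
Let \(\mu\neq0\). The order of vanishing of \(d_\xi\) at \(1/\mu\) is the sum of \(m_E(\lambda)\) over all \(\lambda\) with \(\hat\psi(\lambda-i\xi)=\mu\).
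\end{proposition}

\begin{proof}
Call this order \(e\), and take \(N\) with \(4C_02^{-N}<\abs\mu\). Let \(V_{N,N'}\) be the generalized \(\mu\)-eigenspace of \(R_\xi\) on \(\{u:\iota u\in\Hil_{N,N'}\}\). A generalized \(\mu\)-eigenvector of \(\MR\) lies in the range of \(\MR\) and hence of \(\iota\). So \(\iota\) identifies \(V_{N,N'}\) with the generalized \(\mu\)-eigenspace of \(\MR\), and \(\dim V_{N,N'}=e\).

These spaces decrease as \(N'\) grows, so they all equal \(V:=V_{N,N}\). Thus for \(u\in V\), the norms \(\norm{\Theta_lQ_-u}\) decay faster than any power of \(2^{-l}\), that is, \(Q_-u\) is smooth. Let \(F\) be the union of the wave front sets of the elements of \(V\). Since \(u=Q_+u+Q_-u\), we have \(F\subseteq\WF(Q_+)\). Since \(R_\xi V=V\), the relation \eqref{eq:WF} shows that \(F\subseteq E_0^\perp\) and that every \(\eta\in F\) satisfies \(\Phi_{-a}\eta\in F\) for some \(a\in\supp\psi\). Iterating, we find \(b_k\to\infty\) in a proper cone with \(\Phi_{-b_k}\eta\in\Gamma_+\). The unstable component of \(\Phi_{-b_k}\eta\) tends to \(0\), hence so does the stable component. This forces \(\eta_s=0\). Therefore \(V\subseteq\Dist_u\).

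Conversely, if \(u\in\Dist_u\), then \(Q_-u\) is smooth, and so \(\iota u\in\Hil_{N'',N''}\) for all large \(N''\). Hence each finite-dimensional space of generalized \(\mu\)-eigenvectors in \(\Dist_u\) has dimension at most \(e\). So \(V\) is the full generalized \(\mu\)-eigenspace of \(R_\xi\) on \(\Dist_u\).

In particular, \(V\) is a finite-dimensional representation of \(\fa\), and it is the direct sum of the spaces \(V\cap\Res_E(\lambda)\). The operator \(R_\xi-\hat\psi(\lambda-i\xi)\) is locally nilpotent on \(\Res_E(\lambda)\). This gives the assertion.
\end{proof}

The eigenvalues of \(\MR\) are visible in correlations of smooth sections. If \(v,v'\in\Hil_{N,N}\) have finitely many non-zero entries, then \eqref{eq:intertwine} gives
\begin{equation}\label{eq:visible}
\langle\MR^kv,v'\rangle=\langle R_\xi^kf,g\rangle_{L^2}\qquad(k\ge1),
\end{equation}
where \(f=\pi v\) and \(g=\sum4^{-w(j(\alpha))}J_\alpha^*v'_\alpha\) are smooth. By analytic Fredholm theory, \((1-z\MR)^{-1}\) is meromorphic for \(\abs z\norm\MT<1\). Since such \(v\) and \(v'\) are dense, its polar parts are determined by the numbers \eqref{eq:visible}.

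\begin{lemma}\label{lem:location}
Every resonance satisfies \(\RE\lambda(a)\le\gamma\abs a\) for all \(a\in\W\). For each compact \(Y\subseteq\W\) there are \(c,C>0\) such that
\begin{equation}\label{eq:location}
\RE\lambda(a)\le C-c\abs{\RE\lambda}\qquad\text{for all resonances \(\lambda\) and all \(a\in Y\)}.
\end{equation}
For each \(f\in C_c^\infty(\W)\) and \(\epsilon>0\) there is \(A\) such that \(\abs{\hat f(\lambda-i\xi)}\ge\epsilon\) implies \(\abs{\lambda-i\xi}\le A\), for all resonances \(\lambda\) and all \(\xi\in\fa^*\).
\end{lemma}

\begin{proof}
By \eqref{eq:gamma}, the numbers \eqref{eq:visible} are \(O\bigl((\int\abs{\psi(a)}e^{\gamma\abs a}da)^k\bigr)\). So Proposition~\ref{pro:zeros} gives \(\abs{\hat\psi(\lambda)}\le\int\abs{\psi(a)}e^{\gamma\abs a}da\) for each resonance. Letting \(\psi\) tend to the Dirac mass at a long multiple of \(a\) proves the first assertion.

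Apply it on a compact \(c\)-neighborhood of \(Y\) inside \(\W\), moving \(a\) by a distance \(c\) in the direction of \(\RE\lambda\). This gives \eqref{eq:location}. In the last assertion, \eqref{eq:location} bounds \(\abs{\RE\lambda}\), and the rapid decay of \(\hat f\) on tubes then bounds \(\abs{\IM\lambda-\xi}\).
\end{proof}

\begin{corollary}\label{cor:power}
For each \(\epsilon>0\) there is \(C\) such that, for all \(\xi\in\fa^*\) and \(k\ge1\),
\begin{gather}
\sum_{\abs{\hat\psi(\lambda-i\xi)}\ge\epsilon}m_E(\lambda)\le C\jap\xi^n,\label{eq:count}\\
\Bigl|t_k(\xi)-\sum_{\abs{\hat\psi(\lambda-i\xi)}\ge\epsilon}m_E(\lambda)\,\hat\psi(\lambda-i\xi)^k\Bigr|\le C\jap\xi^n(2\epsilon)^k .\label{eq:power}
\end{gather}
Moreover, for each \(A>0\),
\begin{equation}\label{eq:upper}
\sum_{\abs{\lambda-i\xi}\le A}m_E(\lambda)\le C_A\jap\xi^n .
\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{pro:det} with \(\rho=2/\epsilon\), and let \(z_j\) be the zeros of \(d_\xi\) in \(\abs z\le\rho/2\). Jensen's formula and Proposition~\ref{pro:zeros} give \eqref{eq:count}.

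Landau's lemma \cite[\S3.9, Lemma~\(\alpha\)]{Titchmarsh} says that if \(d\) is holomorphic with \(d(0)=1\) and \(\log\abs d<S\) on \(\abs z\le\rho\), where \(S>1\), then
\[
\Bigl|\frac{d'}d(z)-\sum_j\frac1{z-z_j}\Bigr|\le\frac{CS}\rho\qquad\text{for }\abs z\le\rho/4,
\]
with an absolute constant \(C\). For \(d=d_\xi\), the coefficient of \(z^{k-1}\) on the left is \(\sum_jz_j^{-k}-t_k(\xi)\). Cauchy's estimate gives \eqref{eq:power}.

For \eqref{eq:upper}, choose \(\psi\ge0\), \(\psi\ne0\). Then \(\hat\psi\) is positive on real forms. So \(\abs{\hat\psi}\) is bounded below on \(\{\abs{\RE\lambda}\le A,\ \abs{\IM\lambda}\le c\}\) for some \(c>0\). Cover the ball in \eqref{eq:upper} by a bounded number of imaginary translates of this set and use \eqref{eq:count}.
\end{proof}

\section{The trace formula}\label{sec:trace}

The estimate \eqref{eq:power} is a trace formula for the test functions \(\psi^{*k}e^{-i\xi}\). Because its error is polynomial in \(\xi\), we can pass to arbitrary test functions by Fourier inversion. The sums over tubes below converge absolutely by \eqref{eq:upper}.

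\begin{theorem}\label{the:trace}
Let \(\Cone\) be a proper cone, let \(B>0\) and put \(K=n+\kappa+1\). For every sufficiently large \(A\) there is \(C\) such that
\[
\Bigl|\int f\,d\nu_E-\sum_{\abs{\RE\lambda}\le A}m_E(\lambda)\hat f(\lambda)\Bigr|\le Ce^{-B\abs a}\norm f_{C^K}
\]
whenever \(a\in\Cone\), \(\abs a\ge C\), and \(f\) is smooth and supported in the unit ball around \(a\).
\end{theorem}

\begin{proof}
Let \(Y\) be the closed \(1\)-neighborhood of \(\{b\in\Cone:t\le\abs b\le2t\}\). For large \(t\), all elements of \(Y\) are long. Fix such a \(t\), and a function \(\psi\ge0\) as in Section~\ref{sec:det} that is positive on \(Y\) and has integral \(1\).

Let \(\abs a\ge t\) and \(k=\lfloor\abs a/t\rfloor\). Then \(\supp f\subseteq kY\), so \(\psi^{*k}\ge e^{-Ck}\) on \(\supp f\) by Lemma~\ref{lem:conv}. Also \(\norm{\psi^{*k}}_{C^K}\le\norm\psi_{C^K}\). Hence \(g=f/\psi^{*k}\) satisfies \(\norm g_{C^K}\le e^{C_1k}\norm f_{C^K}\), where \(C_1\) depends only on \(\psi\), \(Y\) and \(K\). Write \(g(b)=\int\tilde g(\xi)e^{-i\xi(b)}d\xi\). As \(g\) is supported in a unit ball,
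\[
\int\abs{\tilde g(\xi)}\jap\xi^n\,d\xi\le Ce^{C_1k}\norm f_{C^K}.
\]
The difference that we have to estimate equals
\[
\int\tilde g(\xi)\Bigl(t_k(\xi)-\sum_{\abs{\RE\lambda}\le A}m_E(\lambda)\hat\psi(\lambda-i\xi)^k\Bigr)d\xi .
\]

Choose \(\epsilon\) with \(2\epsilon e^{C_1}\le e^{-Bt}\). By Lemma~\ref{lem:location}, if \(A\) is large, the tube contains all resonances with \(\abs{\hat\psi(\lambda-i\xi)}\ge\epsilon\), for every \(\xi\). By \eqref{eq:upper} and the rapid decay of \(\hat\psi\), the other resonances in the tube contribute at most
\[
\epsilon^{k-1}\sum_{\abs{\RE\lambda}\le A}m_E(\lambda)\abs{\hat\psi(\lambda-i\xi)}\le C\epsilon^k\jap\xi^n .
\]
So the bracket is \(O(\jap\xi^n(2\epsilon)^k)\) by \eqref{eq:power}. The integral is therefore \(O(e^{-Btk}\norm f_{C^K})\), and \(tk\ge\abs a-t\).
\end{proof}

\section{Lower bounds for the number of resonances}\label{sec:lower}

In this section we are in the scalar case. As in~\cite{JZ}, the starting point is that the contribution of one periodic orbit to a positive measure cannot be cancelled. We use positivity a second time, to bound \(t_k(\xi)\) uniformly in \(\xi\). This prevents a few resonances of high multiplicity from accounting for that contribution.

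Let \(\mathcal N(A,r)\) be the sum of \(m(\lambda)\) over \(\abs{\RE\lambda}\le A\), \(\abs{\IM\lambda}\le r\).

\begin{theorem}\label{the:lower}
Let \(\varphi\) be a smooth Anosov action of \(\R^\kappa\) on a closed manifold.
\begin{enumerate}
\item For every \(\delta>0\) there is \(A\) such that, for all large \(r\), there are at least \(r^{\kappa-\delta}\) resonances with \(\abs{\RE\lambda}\le A\) and \(\abs{\IM\lambda}\le r\) whose imaginary parts have mutual distance at least \(1\).
\item There is \(A\) with \(\limsup_{r\to\infty}\log\mathcal N(A,r)/\log r\ge\kappa\).
\end{enumerate}
\end{theorem}

\begin{proof}
Fix \(\psi\ge0\) as in Section~\ref{sec:det} with integral \(1\). By Lemma~\ref{lem:location}, \(\abs{\hat\psi(\lambda-i\xi)}\le1\) for all resonances. The positivity of \(\nu\) and \eqref{eq:power} with \(\epsilon=1/2\) give
\begin{equation}\label{eq:bounded}
\abs{t_k(\xi)}\le t_k(0)\le C\qquad\text{for all \(k\) and \(\xi\)}.
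\end{equation}

Since \(0\) is a resonance, \(d_0(1)=0\). Hence \(t_{k_0}(0)\ne0\) for some \(k_0\). This means that there are a torus \(\tau\) and \(a_0\in L(\tau)\cap\W\) with \(\psi^{*k_0}(a_0)>0\). Let \(k=jk_0\). The determinant of \(1-P_{\tau,a_0}^j\) grows at most exponentially in \(j\). So Lemma~\ref{lem:conv}, applied to \(\psi^{*k_0}\), shows that the positive measure \(\psi^{*k}\nu\) has an atom of mass at least \(e^{-C_1k}\) at \(ja_0\). Here \(C_1>0\) does not depend on \(j\).

The function \(\prod_{i=1}^\kappa(1-\abs{\xi_i}/r)_+\) has a non-negative Fourier transform, which equals \(r^\kappa\) at the origin. Integrating it against \(e^{i\xi(ja_0)}t_k(\xi)\), we get
\begin{equation}\label{eq:fejer}
\int_{[-r,r]^\kappa}\abs{t_k(\xi)}\,d\xi\ge r^\kappa e^{-C_1k}.
\end{equation}

Let \(0<\delta<1\), and let \(k\) be the least multiple of \(k_0\) with \(2C_1k\ge\delta\log r\). The right side of \eqref{eq:fejer} is at least \(cr^{\kappa-\delta/2}\). Define \(\epsilon\) by
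\[
2\epsilon=\exp\bigl(-2C_1(n+1)/\delta\bigr).
\]
Then \((2\epsilon)^k\le r^{-n-1}\). So the error in \eqref{eq:power} contributes only \(O(r^{\kappa-1})\) to the left side of \eqref{eq:fejer}. Let \(A\) be the constant of Lemma~\ref{lem:location} for \(\psi\) and \(\epsilon\), and put \(r'=\sqrt\kappa\,r+A\).

Let \(\Xi\) be the set of \(\xi\in[-r,r]^\kappa\) for which the sum in \eqref{eq:power} is not empty. By \eqref{eq:bounded} and \eqref{eq:fejer}, its measure is at least \(c'r^{\kappa-\delta/2}\) for large \(r\). Each \(\xi\in\Xi\) satisfies \(\abs{\lambda-i\xi}\le A\) for some resonance \(\lambda\). Take a maximal \(1\)-separated set among the imaginary parts of these resonances. The balls of radius \(A+1\) around its points cover \(\Xi\). So it has at least \(c''r^{\kappa-\delta/2}\) points, all of norm at most \(r'\). This proves (1).

For (2) we may assume that \(\mathcal N(A,r)=O_A(r^\kappa)\) for every \(A\), since otherwise we are done. Let \(\epsilon_0=e^{-2C_1}\) and let \(A_0\le A\) be the corresponding constant of Lemma~\ref{lem:location}. It does not depend on \(\delta\). Split the sum in \eqref{eq:power} according to whether \(\abs{\hat\psi(\lambda-i\xi)}\ge\epsilon_0\). A given resonance occurs only for \(\xi\) in a ball of radius \(A\). Thus \eqref{eq:fejer} implies
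\[
r^\kappa e^{-C_1k}\le C\,\mathcal N(A_0,r')+Ce^{-2C_1k}\mathcal N(A,r')+O(r^{\kappa-1}).
\]
The last two terms are of smaller order than the left side. Hence \(\mathcal N(A_0,r')\ge c_\delta r^{\kappa-\delta/2}\) for large \(r\), and \(\delta\) is arbitrary.
\end{proof}

\begin{proposition}
For every \(\kappa\) there is an Anosov action of \(\R^\kappa\) with \(\mathcal N(A,r)=O_A(r^\kappa)\) for all \(A\).
\end{proposition}

\begin{proof}
Let \(\kappa\) multiplicatively independent units of a totally real field of degree \(\kappa+1\) act on the torus defined by its ring of integers. The suspension of this action of \(\Z^\kappa\) is Anosov, and its periods lie in \(\Z^\kappa\). For \(a\in\Z^\kappa\cap\W\), the sum of \(\vol(\tau)\) over the tori with \(a\in L(\tau)\) is the number of fixed points of the automorphism \(a\). This number equals \(\abs{\det(1-P_{\tau,a})}\). So \(\nu\) is the counting measure on \(\Z^\kappa\cap\W\), and Poisson summation gives
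\[
d_\xi(z)=\prod_{\ell\in\Z^\kappa}\bigl(1-z\hat\psi(2\pi i\ell-i\xi)\bigr).
\]
The number of zeros in any fixed disk is bounded uniformly in \(\xi\). Hence \eqref{eq:count} and \eqref{eq:upper} hold without the factor \(\jap\xi^n\).
\end{proof}

\section{The distribution of periodic tori}\label{sec:tori}

We now read the trace formula in the other direction. The argument uses only that the geometric side is positive and that the multiplicities are integers.

\subsection{Removing the weights}

Consider the counting measure
\[
\nu^\#=\sum_\tau\ \sum_{a\in L(\tau)\cap\W}\vol(\tau)\,\delta_a .
\]
Let \(o\) be the complexified orientation line bundle of \(E_s\). It is flat, and the action lifts to it smoothly. Let \(F_j=\Lambda^jE_0^\perp\otimes o\). The map \(P=P_{\tau,a}\) expands \(E_s\) and contracts \(E_u\). So the sign of \(\det(1-P)=\sum_j(-1)^j\tr\Lambda^jP\) is \((-1)^{\dim E_s}\) times the sign of \(\det(P|_{E_s})\). Therefore
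\[
\nu^\#=\sum_j(-1)^{j+\dim E_s}\nu_{F_j}.
\]
Thus Theorem~\ref{the:trace} holds for \(\nu^\#\), with the integers \(m^\#=\sum_j(-1)^{j+\dim E_s}m_{F_j}\) as multiplicities. The function \(m^\#\) is not identically zero, because \(\nu^\#\) has atoms of mass at least \(\vol(\tau)\) at all positive multiples of the period \(a_0\) found in Section~\ref{sec:lower}.

\subsection{The leading resonances}

Let \((\nu_*,m_*)\) be either \((\nu,m)\) or \((\nu^\#,m^\#)\). Let \(\Sigma=\{\lambda:m_*(\lambda)\ne0\}\) and
\[
H(a)=\sup_{\lambda\in\Sigma}\RE\lambda(a)\qquad(a\in\W).
\]
For \((\nu,m)\) we have \(H=0\) by Lemma~\ref{lem:location}.

\begin{lemma}\label{lem:linear}
On each compact subset of \(\W\), the function \(H\) is the maximum of finitely many real linear forms that belong to \(\Sigma\).
\end{lemma}

\begin{proof}
Let \(f\in C_c^\infty(\W)\), \(g\in C_c^\infty(\fa)\) and \(\epsilon>0\). Cut \(g*f^{*k}\) into \(O(k^\kappa)\) pieces supported in unit balls, and apply Theorem~\ref{the:trace} with large \(B\). We get
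\begin{equation}\label{eq:gf}
\int g*f^{*k}\,d\nu_*=\sum_{\abs{\hat f(\lambda)}\ge\epsilon}m_*(\lambda)\hat g(\lambda)\hat f(\lambda)^k+O(\epsilon^k)\qquad(k\to\infty).
\end{equation}
The sum is finite by Lemma~\ref{lem:location} and \eqref{eq:upper}.

Let \(\psi\in C_c^\infty(\W)\) be a probability density and let \(\rho=\max_\Sigma\abs{\hat\psi}\). Fix \(\lambda\in\Sigma\). Put \(f=\psi e^{-i\IM\lambda}\) and \(\epsilon=\hat\psi(\RE\lambda)/2>0\). Choose \(g\) so that \(\hat g\) equals \(1\) at \(\lambda\) and vanishes at the other points of the sum in \eqref{eq:gf}. We have \(\abs{g*f^{*k}}\le g_1*\psi^{*k}\) for any test function \(g_1\ge\abs g\). Since \(\nu_*\) is positive, \eqref{eq:gf} for both sides gives \(\hat\psi(\RE\lambda)^k=O(\rho^k+\epsilon^k)\). Thus
\[
\hat\psi(\RE\lambda)\le\rho\qquad\text{for all }\lambda\in\Sigma .
\]
But \(\abs{\hat\psi(\lambda)}<\hat\psi(\RE\lambda)\) unless \(\lambda\) is real. Hence \(\rho\) is attained at a real form \(\lambda_\psi\in\Sigma\).

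Now let the support of \(\psi\) shrink to a point \(a\). The forms \(\lambda_\psi\) stay bounded by \eqref{eq:location}, so they range over a finite set. One of them therefore dominates \(\RE\lambda\) at \(a\) for all \(\lambda\in\Sigma\). By \eqref{eq:location} again, finitely many such forms suffice on a compact set.
\end{proof}

The treatment of the multiplicities in the next theorem is a standard device for zeros of \(L\)-functions on the edge of the critical strip. It goes back to Deligne~\cite{Deligne}. We use it in the form given by Meyer \cite[Section~6.2]{Meyer}, in which the multiplicity is viewed as a positive definite function on a discrete group.

\begin{theorem}\label{the:tori}
Let \(\mathcal U\subseteq\W\) be a non-empty open cone on which \(H\) equals a linear form \(\lambda_0\). For \(f\in C_c^\infty(\fa)\) and \(a\to\infty\) in a closed convex cone inside \(\mathcal U\cup\{0\}\),
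\begin{equation}\label{eq:asymptotic}
\int f(b-a)e^{-\lambda_0(b)}\,d\nu_*(b)=\sum_{\xi\in\fa^*}m_*(\lambda_0+i\xi)\hat f(i\xi)e^{i\xi(a)}+o(1).
\end{equation}
The function \(\xi\mapsto m_*(\lambda_0+i\xi)\) is positive definite, and \(m_*(\lambda_0)\) is a positive integer. For every closed ball \(\Omega\subseteq\mathcal U\),
\begin{equation}\label{eq:average}
\int_{t\Omega}e^{-\lambda_0(b)}\,d\nu_*(b)\sim m_*(\lambda_0)\vol(\Omega)\,t^\kappa\qquad(t\to\infty).
\end{equation}
If \(m_*(\lambda_0)=1\), then \(\xi\mapsto m_*(\lambda_0+i\xi)\) is a character with values \(\pm1\) of a discrete subgroup of \(\fa^*\), extended by zero.
\end{theorem}

\begin{proof}
By Theorem~\ref{the:trace} and a partition of unity, the left side of \eqref{eq:asymptotic} equals
\[
\sum_{\abs{\RE\lambda}\le A}m_*(\lambda)\hat f(\lambda-\lambda_0)e^{(\lambda-\lambda_0)(a)}+o(1)
\]
for large \(A\). For \(\lambda\in\Sigma\), the linear form \(\lambda_0-\RE\lambda\) is non-negative on the open cone \(\mathcal U\). So it either vanishes identically or tends to infinity with \(a\). Dominated convergence gives \eqref{eq:asymptotic}.

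If \(f\ge0\), the almost periodic function on the right of \eqref{eq:asymptotic} is non-negative up to \(o(1)\) on arbitrarily large balls. Computing its Fourier--Bohr coefficients as means over these balls, we see that \(m_*(\lambda_0+i\xi)\hat f(i\xi)\) is positive definite on the discrete group \(\fa^*\). Letting \(f\) tend to the Dirac mass at \(0\) removes the factor \(\hat f\). Lemma~\ref{lem:linear} shows that \(\lambda_0\in\Sigma\), and hence \(m_*(\lambda_0)\ge1\).

To get \eqref{eq:average}, take \(f\ge0\) with integral \(1\) and integrate \eqref{eq:asymptotic} over \(a\in t\Omega\). The terms with \(\xi\ne0\) contribute \(o(t^\kappa)\). The smoothing changes the left side by \(O(t^{\kappa-1})\), because \eqref{eq:asymptotic} bounds the mass of \(e^{-\lambda_0}\nu_*\) on unit balls.

Finally, write \(m_*(\lambda_0+i\xi)=\langle V_\xi v,v\rangle\) for a unitary representation \(V\) of the discrete group \(\fa^*\). If \(m_*(\lambda_0)=1\), then \(\norm v=1\). The integer \(\langle V_\xi v,v\rangle\) is then non-zero exactly when \(V_\xi v=\pm v\). These \(\xi\) form a subgroup on which the sign is a character. It is discrete by \eqref{eq:upper}.
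\end{proof}

\subsection{Actions that preserve a volume}

Suppose that \(\varphi\) preserves a smooth positive probability density. Recall that it is \emph{weakly mixing} if the constants are the only joint eigenfunctions in \(L^2\).

\begin{corollary}
Let \(\varphi\) be a volume preserving, weakly mixing Anosov action, and let \(\Cone\) be a proper cone with non-empty interior.
\begin{enumerate}
\item For every ball \(\Omega\subseteq\fa\), we have \(\nu(a+\Omega)\to\vol(\Omega)\) as \(a\to\infty\) in \(\Cone\).
\item The action does not mix superexponentially: there are \(B>0\) and smooth \(f,g\) such that \(\langle U_af,g\rangle-\int f\int\bar g\) is not \(O(e^{-B\abs a})\) on \(\Cone\).
\end{enumerate}
\end{corollary}

\begin{proof}
Choose the Riemannian metric so that its volume is the invariant one. Let \(\psi\) be a probability density as in Section~\ref{sec:det}, supported in \(\Cone\).

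Since \(\abs{\hat\psi(i\xi')}<1\) for \(\xi'\ne0\), the spectral theorem shows that \(R_\xi^k\) converges strongly on \(L^2\) to the projection onto the joint eigenspace for \(e^{i\xi}\). This projection has rank one for \(\xi=0\) and vanishes otherwise. By \eqref{eq:visible}, the algebraic multiplicity of the eigenvalue \(1\) of \(\MR\) is at most \(1\) for \(\xi=0\) and is \(0\) otherwise. Hence \(m(0)=1\) and \(m(i\xi)=0\) for \(\xi\ne0\). Now (1) follows from \eqref{eq:asymptotic} with \(\lambda_0=0\), by approximating the indicator function of \(\Omega\) from above and below.

If (2) failed, we would have \(\langle R_\xi^kf,g\rangle=\hat\psi(-i\xi)^k\int f\int\bar g+O(\epsilon^k)\) for all smooth \(f,g\) and all \(\epsilon>0\). By \eqref{eq:visible}, \(d_\xi\) would have no zeros beyond the single one contributed by the resonance \(0\). But Theorem~\ref{the:lower} provides a resonance \(\lambda\ne0\). For \(\xi=\IM\lambda\), it contributes a further zero at \(1/\hat\psi(\RE\lambda)\) by Proposition~\ref{pro:zeros}.
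\end{proof}

\end{document}
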